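# The abelianization and amalgam structure of the plane Cremona group

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $k$ be a field and $G=\operatorname{Bir}_k(\mathbb P^2)$. Lamy and Zimmermann [LZ] proved that if $k$ is perfect and has a Galois extension of degree 8, then $G$ is a nontrivial amalgam and surjects onto a free product of groups $\mathbb Z/2$ indexed by Bertini involutions. This detects part of the abelianization of $G$. The other results known on these questions are as follows.

- If $k$ is algebraically closed, $G$ is perfect, and it is not a nontrivial amalgam (Cornulier [C]).
- For $k=\mathbb R$, Zimmermann computed the abelianization [Z1] and proved that $G$ is a nontrivial amalgam [Z2].
- Schneider [S1] constructed quotients of $G$ from links of large degree between conic bundles, for $k$ perfect with $[\bar k:k]>2$. Bernasconi, Fanelli, Schneider and Zimmermann [BFSZ] extended these and the Bertini quotients to imperfect fields.
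- Zimmermann [Z3] obtained free product quotients from Geiser involutions. Schneider [S2] found further ones over $\mathbb F_2$.
- For $k$ perfect, Lamy and Schneider [LS] proved that $G$ is generated by involutions.

These quotients are nontrivial free products only if $k$ has an extension of degree between 2 and 8. To my knowledge, the abelianization map has been determined only for algebraically closed fields and for $\mathbb R$. We settle the amalgam question over every field and compute the abelianization over every perfect field.

**Theorem A.** *Let $k$ be any field. Then $\operatorname{Bir}_k(\mathbb P^2)$ is a nontrivial amalgam if and only if $k$ is not algebraically closed.*

The "only if" part is Cornulier's theorem.

A *pointed conic bundle* is a pair $(X/B,P)$, where $X\to B\simeq\mathbb P^1$ is a relatively minimal conic bundle on a $k$-rational surface and $P\in B$ is a closed point with fibre $X_P\simeq\mathbb P^1_{k(P)}$. Two pairs have the same *class* if there is a birational map $X\dashrightarrow X'$ over an isomorphism $B\to B'$ taking $P$ to $P'$. The *type* of a class is $[n,d]$, where $n=K_X^2\in\{5,6,8\}$ and $d=\deg P$.

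Three points of degree 2 in general position in $\mathbb P^2$ give three classes of type $[6,2]$: take the pencil of conics through two of the points, pointed at the image of the third. We call the set of these classes, which need not be distinct, a *triad*.

**Theorem B.** *Let $k$ be perfect. Let $I$ be the disjoint union of the following sets:*

1. *the isomorphism classes of $k$-rational del Pezzo surfaces of Picard rank 2 and degree at most 3;*
2. *the classes of type $[8,d]$ with $d\ge3$, that is, the $\operatorname{PGL}_2(k)$-orbits of closed points of $\mathbb P^1$ of degree at least 3;*
3. *the classes of type $[5,d]$ with $d\ge2$, and of type $[6,d]$ with $d\ge3$;*
4. *the triads.*

*Counting Sarkisov links by the rule in §4 defines a surjective homomorphism*
$$\operatorname{sgn}\colon \operatorname{Bir}_k(\mathbb P^2)\longrightarrow\bigoplus_I\mathbb Z/2$$
*whose kernel is exactly the commutator subgroup.*

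For example, let $f\in k[t]$ be irreducible. The involution $(t,u)\mapsto(t,f(t)/u)$ is a product of commutators if and only if $\deg f\le2$. Two such involutions with $\deg f\ge 3$ agree modulo commutators if and only if the two closed points $\{f=0\}$ are projectively equivalent. Every cubic extension of $k$, and every $k$-rational cubic surface of Picard rank 2, gives its own homomorphism onto $\mathbb Z/2$.

The idea of counting links comes from [LZ] and [S1]. The symmetry of relations under Geiser and Bertini involutions is exploited in [LS] and [Z3].

## 2. The Sarkisov program

Until §6, $k$ is perfect, and surfaces are smooth, projective and $k$-rational. *Rank* means Picard rank over $k$. A *$d$-point* is a closed point of degree $d$. A *line* on a del Pezzo surface is a $(-1)$-curve over $\bar k$, and a *$k$-line* is a line defined over $k$. We write $X(a)$, or $X(a,b)$, for a del Pezzo surface obtained from $X$ by blowing up an $a$-point, or an $a$-point and a $b$-point.

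A *rank $r$ fibration* is a del Pezzo surface of rank $r$, fibred over a point, or a conic bundle of relative rank $r$. We call rank 1 fibrations *models*. A rank 2 fibration dominates exactly two models, and the induced birational map between them is a *link*.

The rank 2 fibrations dominated by a rank 3 fibration $Z$ form the sides of a *polygon*, which is a relation between links.

- If $Z$ is fibred over a curve, the polygon is a square. It says that links over two distinct points of the base commute.
- If $Z$ is fibred over a point, the sides are the conic bundle structures on $Z$ and the del Pezzo surfaces obtained by contracting one Galois orbit of disjoint lines.

Let $\Gamma$ be the graph whose vertices are the isomorphism classes of models and whose edges are the isomorphism classes of rank 2 fibrations. We use four known facts.

**(F1)** [LZ, Theorem 3.1]. The groupoid of birational maps between models is generated by links and isomorphisms of models. Its relations are generated by the polygons and the trivial relations: composing isomorphisms with each other or with links, and cancelling a link with its inverse.

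**(F2)** [I; LS, Theorem 2.4]. The del Pezzo models are $\mathbb P^2$, quadrics $Q\simeq R_{L/k}\mathbb P^1$ with $L/k$ quadratic, and surfaces $X_6$, $X_5$ of degrees 6 and 5. Blowing up a rational point gives
$$Q(1)=\mathbb P^2(2),\qquad X_6(1)=Q(3),\qquad X_5(1)=\mathbb P^2(5).$$
The conic bundle models are the Hirzebruch surfaces $\mathbb F_m$ (type 8), the surfaces $Q(2)$ fibred by the planes through the 2-point (type 6), and the surfaces $\mathbb P^2(4)$ fibred by the conics through the 4-point (type 5).

**(F3)** [LS, Corollary 1.2]. The group $A=G/[G,G]$ is killed by 2.

**(F4)** (Classical, in every characteristic.) On a del Pezzo surface of degree at least 4, at most two lines pass through any point, and blowing up a rational point off the lines gives a del Pezzo surface. A del Pezzo surface of degree at most 2 has an involution over $k$, the Geiser or Bertini involution, which acts as $-1$ on $K^\perp$.

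A rank 2 fibration over a curve is the blow-up of a model $X/B$ at a $k(P)$-point of a smooth fibre $X_P$. Its link is the elementary transformation at that point. We give this link the class and type of $(X/B,P)$, and call $\deg P$ its *degree*.

We need eight polygons explicitly; compare [LS, Appendix B]. In the table, $H$ is the hyperplane class, $F_1,F_2$ are the rulings of $\mathbb F_0$, and $E,E'$ are the exceptional divisors in order. Each side is specified by its contracted divisor or its fibre class. Cyclically consecutive classes are orthogonal, so each list closes up and is the whole polygon.

| $Z$ | classes in cyclic order | corresponding sides |
|---|---|---|
| $\mathbb P^2(1,1)$ | $E,\ E',\ H-E,\ H-E-E',\ H-E'$ | $\mathbb P^2(1),\mathbb P^2(1),[8,1],\mathbb F_0,[8,1]$ |
| $\mathbb F_0(2)$ | $F_1,\ E,\ F_2,\ 2F_2-E,\ F_1+F_2-E,\ 2F_1-E$ | $[8,2],\mathbb F_0$, three times |
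| $\mathbb P^2(1,3)$ | $E,\ E',\ H-E,\ 3H-3E-E',\ 2H-E-E',\ 3H-2E'$ | $\mathbb P^2(3),\mathbb P^2(1),[8,3],\mathbb F_0,[8,3],\mathbb P^2(1)$ |
| $\mathbb P^2(2,2)$ | $E,\ E',\ H-E,\ 2H-E-E',\ H-E'$ | $\mathbb P^2(2),\mathbb P^2(2),Q(2),[6,1],Q(2)$ |
| $\mathbb P^2(1,4)$ | $E,\ E',\ H-E,\ 4H-4E-E',\ 2H-E-E',\ 2H-E'$ | $\mathbb P^2(4),\mathbb P^2(1),[8,4],\mathbb P^2(1),\mathbb P^2(4),[5,1]$ |
| $\mathbb P^2(2,3)$ | $E,\ E',\ H-E,\ 2H-E-E',\ 3H-2E'$ | $\mathbb P^2(3),\mathbb P^2(2),Q(3),Q(3),\mathbb P^2(2)$ |
| $Q(2,2)$ | $E,\ E',\ H-E,\ 2H-2E-E',\ 2H-E-2E',\ H-E'$ | $Q(2),Q(2),[6,2]$, twice |
| $\mathbb F_0(4)$ | $F_1,\ E,\ F_2,\ 4F_2-E,\ F_1+2F_2-E,\ 4F_1+4F_2-3E,\ 2F_1+F_2-E,\ 4F_1-E$ | $[8,4],\mathbb F_0$, four times |

On a model of type 6 or 5, a rational point of a smooth fibre lies on no line. So every rank 2 fibration of type $[6,1]$ is a side of some $\mathbb P^2(2,2)$, and every one of type $[5,1]$ is a side of some $\mathbb P^2(1,4)$.

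## 3. Conic bundles and quartic del Pezzo surfaces

The first lemma is standard; see [S1, §3].

**Lemma 1.** *A birational map $g\colon X\dashrightarrow X'$ over $B$ between conic bundle models is a product of a $B$-isomorphism and links over the points above which $g$ is not an isomorphism. In particular, $g$ is an isomorphism near the singular fibres.*

*Proof.* Suppose $g$ is not an isomorphism over $P$, and let $W$ be its minimal resolution. The fibres $X_P$ and $X'_P$ are irreducible over $k$, so neither $W\to X$ nor $W\to X'$ is an isomorphism over $P$. By minimality, the first curve over $P$ contracted by $W\to X'$ is the strict transform of $X_P$. Thus the self-intersection of each geometric component of $X_P$ strictly drops, and ends at $-1$. So $X_P$ is smooth, with exactly one blown-up point on each geometric component. Performing the link there shortens the resolution. ∎

The next lemma is a version, over a fixed base, of comparisons made in [LS].

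**Lemma 2.** *Let $X/B$ and $X'/B$ be models that are birational over $B$.*

*(a) In type 5, they are $B$-isomorphic.*

*(b) In type 6, links of degree 1 from $X$ exist. Either $X\simeq_BX'$, or every such link leads to a model $B$-isomorphic to $X'$.*

*Proof.* (a) Let $p,p'$ be the two 4-points. The six components of the singular fibres correspond to the edges of a tetrahedron with vertex set $p$, and the fibres to pairs of opposite edges. Lemma 1 gives a Galois-equivariant bijection between the edges of $p$ and those of $p'$, preserving opposite pairs.

The permutations of the edges preserving this pairing form the group $S_4\times\langle o\rangle$, where $o$ sends each edge to its opposite. After composing with $o$ if necessary, our bijection therefore comes from a unique bijection $p\to p'$, which is Galois-equivariant. This extends to a projectivity over $k$, giving $X\simeq X'$. The induced automorphism of $B$ fixes three geometric points, so it is the identity.

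(b) Each singular fibre has at most one rational point, and $|X(k)|=|Q(k)|\ge5$. So links of degree 1 exist.

Let $L$ be the residue field of the blown-up 2-point of $Q$, and let $N$ be its norm form. Then $Q$ has an equation $N(x,y)=f(t_0,t_1)$, with $f$ a separable binary quadratic form, and $X/B$ is
$$N(x,y)=f(t_0,t_1)z^2. \tag{1}$$
Let $M$ be the quadratic étale algebra defined by $f$, and $L'$ the field of definition of the rulings of $Q$. The associated quadratic characters satisfy $\chi_{L'}=\chi_L+\chi_M$.

Let $(L_1,f_1)$ be the corresponding data for $X'$. By Lemma 1 the singular fibres agree. Hence $f_1=cf$ with $c\in k^*$, and $L_1\otimes M\simeq L\otimes M$ over $M$. So $L_1$ is $L$ or $L'$.

If $L_1=L$, the isomorphism of generic fibres shows that the cyclic algebra $(L/k,c)$ splits over $k(t)$, hence over $k$. Then $c$ is a norm from $L$, and $X\simeq_BX'$. Finally, the polygon $\mathbb P^2(2,2)$ shows that any link of degree 1 exchanges the roles of $L$ and $L'$. This reduces the case $L_1=L'$ to the previous one. ∎

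The following moving lemma will show that the image of a link in the abelianization depends only on its class.

**Lemma 3.** *Let $X/B$ and $X'/B$ be models that are birational over $B$. Let $P\in B$ have degree $d\ge2$, and let $x,x'$ be $k(P)$-points of smooth fibres $X_P,X'_P$. Then some product of $B$-isomorphisms and links of degree less than $d$ maps $X$ to $X'$ and sends $x$ to $x'$.*

*Proof.* In type 8, links of degree 1 reduce us to $X=X'=B\times\mathbb P^1$. The maps $u\mapsto1/u$ and $u\mapsto u+p(t)$, with $p\in k[t]$, generate a group acting transitively on $\mathbb P^1(k(P))$. They are isomorphisms away from $t=\infty$, so Lemma 1 applies.

In types 5 and 6, Lemma 2 lets us assume $X=X'$, and we may assume $x\ne x'$. Write $X=\{q=0\}$, where $q$ is a ternary quadratic form with polar form $b$. In type 5, $q=t_0q_0+t_1q_1$. In type 6, $q$ is given by (1).

Consider vectors $w$ of three binary forms in $t_0,t_1$, of degrees $(m,m,m)$ in type 5 and $(m,m,m-1)$ in type 6. Then $q(w)$ is a binary form of degree $e=2m+1$ or $e=2m$, respectively. In both cases these vectors form a space of dimension at least $(3e+3)/2$. A relatively minimal conic bundle with singular fibres has no section, so $w\neq0$ implies $q(w)\ne0$.

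Choose $m$ so that $e\in\{d-1,d\}$. Let $v,v'\in k(P)^3$ represent $x,x'$. Require $w(P)\in\langle v,v'\rangle$, which imposes $d$ linear conditions over $k$.

- If $e=d-1$, there is a nonzero solution, since $3d/2>d$.
- If $e=d$, choose any $y\in X(k)$, lying over $R\in B(k)$. Require also that $w(R)$ lie in the one-dimensional subspace representing $y$. This adds two conditions. There is a nonzero solution, since $(3d+3)/2>d+2$, and $q(w)$ vanishes at $R$.

In both cases every irreducible factor of $q(w)$ has degree less than $d$. The reflection
$$\tau(\xi)=\xi-\frac{b(\xi,w)}{q(w)}\,w$$
is a birational self-map of $X$ over $B$, and is an isomorphism where $q(w)\ne0$. By Lemma 1 it has a factorization of the required kind. Write $w(P)=\alpha v+\beta v'$. Then $\alpha\beta\, b(v,v')=q(w)(P)\ne0$, and $\tau(v)=-(\beta/\alpha)v'$. ∎

Let $S\subset\mathbb P^4$ be a quartic del Pezzo surface and $x\in S(k)$ a point off the lines. The blow-up $S_x$ is a cubic surface, with a conic bundle $|-K-E_x|$.

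**Lemma 4.** *The base of this conic bundle is the pencil of quadrics containing $S$. Over this base, the generic fibre up to isomorphism and the locus of singular fibres do not depend on $x$.*

*Proof.* Take $x=[1:0:0:0:0]$, and write the pencil as $q_t=x_0\ell_t+r_t$, with $\ell_t,r_t$ forms in $x_1,\dots,x_4$. Projection from $x$ identifies the fibre over $t$ with the conic $\ell_t=r_t=0$. This is the conic of the form induced by $q_t$ on $x^\perp/x$. The form $q_t$ is the orthogonal sum of this form and a hyperbolic plane. So the conic is singular exactly when the quadric is.

Let $y\ne x$ be another such point. The line $xy$ is not in $S$, so $x$ and $y$ are not orthogonal for the generic $q_t$. Hence $x^\perp/x\simeq\langle x,y\rangle^\perp\simeq y^\perp/y$ over $k(t)$. ∎

**Lemma 5.** *Suppose $S$ has rank 2. It has one $k$-line if it is an $X_5(1)$, and none otherwise. Rational points not on a $k$-line exist, and they lie on no line. For such a point $x$, the $k$-lines of $S_x$ are $E_x$ and the $k$-line of $S$, if there is one.*

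*Proof.* By (F2), $S$ has no conic bundle structure. So it contains neither a conic defined over $k$ nor a Galois orbit consisting of two meeting lines. By (F4), a rational point on a line therefore lies on a $k$-line.

Contracting a $k$-line shows that $S=X_5(1)=\mathbb P^2(5)$. A $k$-line spans an extremal ray, so the only one is the conic through the 5-point, and $\mathbb P^2$ has rational points off this conic. In the other cases any rational point will do. Finally, the lines of $S_x$ are $E_x$, the lines of $S$, and the conics through $x$. ∎

For $S$ of rank 2, the conic bundle on $S_x$ is a rank 2 fibration. By Lemmas 1 and 4, its class does not depend on $x$. We denote it by $c(S)$. Its type is $[8,5]$, $[6,3]$ or $[5,2]$, so $c(S)\in I$.

**Proposition 6.** *Every class of type $[6,2]$ belongs to exactly one triad. The two conic bundles on a surface $Q(2,2)$ have their classes in the same triad, and any two distinct members of a triad arise in this way.*

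*Proof.* Let $W$ be the blow-up of three 2-points in general position in $\mathbb P^2$. Let $\ell_1,\ell_2,\ell_3$ be the $k$-lines through them. The triad consists of the classes $c_i$ of the conic bundles $|-K_W-\ell_i|$, each pointed at the image of the $i$-th 2-point. Contracting $\ell_i$ gives a surface $Z_i=Q(2,2)$, whose two conic bundles have the other two classes.

Conversely, let $Z=Q(2,2)$. Eight of its lines form orbits of two disjoint lines. The other eight form the four geometric singular fibres that survive in the models of its two conic bundles. So at most four rational points lie on lines, while $|Z(k)|\ge5$. Blowing up a rational point off the lines gives a surface $W$ as above, with $Z=Z_3$. By Lemma 4, $c_3$ does not depend on that point. So $Z$ determines a triad $T(Z)$, and $T(Z_1)=T(Z_2)=T(Z_3)$.

Every class $(X/B,P)$ of type $[6,2]$ occurs on some $Z$. Indeed, choose a $k(P)$-point $x\in X_P$ off the two exceptional sections of $X\to Q$. Its two geometric points lie on no line of $X$ and in different fibres. They are not on a common ruling, since $Q$ contains no straight line over $k$. So $\operatorname{Bl}_xX$ is del Pezzo.

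It remains to prove that $T(Z)=T(Z')$ when $Z/B$ and $Z'/B$ have the same class. We first make an observation. Let $Z\dashrightarrow Z''$ be the elementary transformation over $B$ at a rational point $y$ of a smooth fibre.

> (∗) $Z''$ is del Pezzo if and only if $y$ lies on no line. In that case $T(Z'')=T(Z)$.

Indeed, a line through $y$ would be a section, and would become a $(-2)$-curve. If there is none, then $Z$ and $Z''$ are two of the surfaces $Z_i$ for $W=\operatorname{Bl}_yZ$.

Now write $Z=\operatorname{Bl}_xX$ and $Z'=\operatorname{Bl}_{x'}X'$, with $x,x'$ over $P$. By Lemma 2(b) and (∗), we may assume $X=X'$ and $x\ne x'$. Take the reflection $\tau$ in the proof of Lemma 3, with $e=d=2$ and with $y$ off the lines of $Z$. Its vector $w$ has degrees $(1,1,0)$. If $w$ vanishes somewhere, it is a linear form times a constant vector. Then $\tau$ is an automorphism and $Z\simeq Z'$.

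Otherwise, let $R'$ be a zero of $q(w)$ with smooth fibre. Over the completed local ring at $R'$, the form $q$ is similar to the determinant on traceless $2\times2$ matrices. The conic becomes $\mathbb P^1$, and $\tau$ acts through the primitive matrix $w$. By Smith normal form, $\tau$ requires $\operatorname{ord}_{R'}q(w)$ links over $R'$, and the first is centred at $w(R')$.

So $\tau$ is a product of at most two links of degree 1, and we can take the first at $y$. They lift to $Z\dashrightarrow Z''\dashrightarrow Z'$, where the second map may be an isomorphism. By (∗), $Z''$ is del Pezzo and $T(Z)=T(Z'')=T(Z')$. ∎

## 4. The signature

Put $V=\bigoplus_I\mathbb Z/2$. Define a function $s$ from the edges of $\Gamma$ to $V$ as follows.

| rank 2 fibration | value of $s$ |
|---|---|
| del Pezzo surface $S$ of degree $\le3$ | its isomorphism class |
| del Pezzo surface $S$ of degree $4$ | $c(S)$ |
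| del Pezzo surface of degree $\ge5$ | $0$ |
| type $[8,1]$, $[8,2]$ or $[6,1]$ | $0$ |
| type $[5,1]$ | the $\operatorname{PGL}_2(k)$-orbit of the base 4-point on the conic $X_P\simeq\mathbb P^1$ |
| type $[6,2]$ | the triad containing its class |
| any other type | its class |

On conic bundles, $s$ depends only on the class. For type $[5,1]$ this follows from Lemma 2(a).

**Proposition 7.** *Summing $s$ over the links of a factorization gives a well-defined surjective homomorphism $\operatorname{sgn}\colon G\to V$.*

*Proof.* By (F1), we must show that $s$ sums to zero over each polygon. In a square over a curve, opposite sides have the same class. Now let $Z$ be a del Pezzo surface of rank 3.

*Degree at most 2.* The involution in (F4) permutes the sides. It fixes none, because an invariant divisor class is a multiple of $K_Z$, whereas contracted divisors and fibres have square at most 0. So the sides fall into isomorphic pairs.

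*Degree 3.* The conic bundles on $Z$ are the pencils $|-K_Z-\ell|$, with $\ell$ a $k$-line. The sides of degree 4 are the contractions of the $k$-lines. The two sides attached to $\ell$ have the same value, by the definition of $c(S)$. All other sides have value 0.

*Degree at least 4.* A side with nonzero value has type $[8,3]$, $[8,4]$, $[5,1]$ or $[6,2]$. This leaves four cases.

- $Z=\mathbb P^2(1,3)$. The two sides $[8,3]$ give cubic points of $\mathbb P^1$ with the same residue field. Such points are projectively equivalent.
- $Z=\mathbb P^2(1,4)$. Projection from the rational point identifies the conic through the five geometric points with the base of the side $[8,4]$. So the sides $[8,4]$ and $[5,1]$ have the same value.
- $Z=Q(2,2)$. Apply Proposition 6.
- $Z=\mathbb F_0(4)$. Let $(u_i,v_i)$ be the four geometric points, with $F_1=\{u=\text{const}\}$. Members of $|F_1+2F_2-E|$ have equations $a(v)u=a'(v)$, with $a,a'$ of degree at most 2 and $a'(v_i)=u_ia(v_i)$. Put $\alpha_i=a(v_i)/\prod_{j\ne i}(v_i-v_j)$. By Lagrange interpolation, the conditions on the $\alpha_i$ are $\sum\alpha_i=\sum u_i\alpha_i=0$. Their solutions are
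$$\alpha_i=\frac{\lambda-\mu u_i}{\prod_{j\ne i}(u_i-u_j)}.$$
This parametrizes the pencil over $k$, and its reducible members are at $\lambda/\mu=u_i$. So this side has the same class as the side $F_1$. By symmetry, the other two sides $[8,4]$ also cancel.

For surjectivity, note that by (F2) every model other than the surfaces $X_5$ is joined to $\mathbb P^2$ by edges with $s=0$. So the image contains the value of every edge not touching an $X_5$. This includes all elements of $I$ in families 2, 3 and 4. Each $X_5$ is joined to $\mathbb P^2$ by an edge $X_5(1)$, whose value is one of these elements. Hence the image contains the value of every edge. ∎

## 5. The kernel of the signature

For a rational surface $X$, the homomorphism $\operatorname{Bir}(X)\to A$ does not depend on the choice of a birational map $X\dashrightarrow\mathbb P^2$. We say that an element *dies* if its image in $A$ is zero.

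**Lemma 8.** *Every automorphism of a model dies.*

*Proof.* *The plane.* The abelianization of $\operatorname{PGL}_3(k)$ is $k^*/k^{*3}$. So linear maps die by (F3).

*Hirzebruch surfaces.* The automorphism group of the fibration $\mathbb F_m\to\mathbb P^1$ is generated by conjugates of maps $(t,u)\mapsto(at+b,cu+p(t))$. Each is the product of a linear map and an element of the perfect group $\operatorname{PSL}_2(k(t))$. The exchange of the rulings of $\mathbb F_0$ is linear in affine coordinates, so it dies too.

*Quadrics.* The group $\operatorname{Aut}(Q)$ is 2-transitive on $Q(k)=\mathbb P^1(L)$, so it is generated by point stabilizers. Projection from the fixed point conjugates each stabilizer into $\operatorname{PGL}_3(k)$.

*Types 5 and 6.* Automorphisms descend to $\mathbb P^2$ and to $Q$, respectively.

*The surfaces $X_5$.* Rank 1 means that the Galois group acts transitively on the five conic pencils. The group $\operatorname{Aut}(X_5)$ is the centralizer of its image in $S_5$, so it has order 1 or 5. Apply (F3).

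*The surfaces $X_6$.* We first show that automorphisms of any $\mathbb P^2(3)$ die. Identify $\mathbb P^2$ with the projectivization of a cubic field $M$, so that the 3-point corresponds to the primitive idempotents of $M\otimes\bar k$. An automorphism of $\mathbb P^2(3)$ is linear, or a linear map composed with inversion in $M$. Inversion fixes the point 1, so it lifts to $\mathbb P^2(1,3)$. It preserves the side $\mathbb P^2(3)$ of the hexagon, hence also the opposite side $\mathbb F_0$. So it is conjugate to an automorphism of $\mathbb F_0$, and dies.

The complement of the six lines of $X_6$ contains all rational points, and is a torsor under a torus $\mathbb T$ acting on $X_6$. Choose an origin 1. Then $\operatorname{Aut}(X_6)$ is generated by $\mathbb T(k)$ and the stabilizer of 1. This stabilizer acts on $X_6(1)=Q(3)$, descends to $Q$, and dies.

Translation by $a\ne1$ is the product of the automorphism $u\mapsto u^{-1}$, which fixes 1, and the automorphism $\iota\colon u\mapsto au^{-1}$, which exchanges 1 and $a$. On $X_6(1)$, the lines other than the exceptional curve form Galois orbits of sizes 6 and 3, so they avoid $a$. Thus $\iota$ lifts to the del Pezzo surface $X_6(1,1)=\mathbb P^2(2,3)$. It preserves the unique side $\mathbb P^2(3)$ of the pentagon, so it dies. ∎

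**Proof of Theorem B.** For each model $X$, choose a birational map $\theta_X\colon X\dashrightarrow\mathbb P^2$. Take $\theta_{\mathbb P^2}=\mathrm{id}$, and let the choices for isomorphic models differ by isomorphisms. For $g\colon X\dashrightarrow X'$, let $h(g)\in A$ be the image of $\theta_{X'}g\theta_X^{-1}$.

The function $h$ is additive under composition, and it restricts to the abelianization map on $G$. By Lemma 8 it vanishes on isomorphisms. With (F3), this shows that its value on a link depends only on the edge of $\Gamma$. We show that, for suitable $\theta_X$, there is a linear map $\bar h\colon V\to A$ with $h=\bar h\circ s$ on all edges.

*Step 1: a tree.* Consider the edges
$$\mathbb P^2(1),\quad [8,1],\quad Q(1),\quad X_6(1),\quad Q(2),\quad \mathbb P^2(4).$$
They form a tree containing every vertex except the surfaces $X_5$. Indeed, each such vertex other than $\mathbb P^2$ has exactly one of these edges leading towards $\mathbb P^2$. Uniqueness holds because automorphisms act transitively on $Q(k)$, on $X_6(k)$, and on the rational points of $\mathbb F_m$ off the negative section for $m\geq1$.

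Choose the $\theta_X$ along this tree, so that $h$ vanishes on it. The polygons $\mathbb P^2(1,1)$ and $\mathbb P^2(2,2)$ then show that $h$ vanishes on the edge $\mathbb F_0$ and on all edges of type $[6,1]$.

*Step 2: induction on the degree.* Fix $n\in\{5,6,8\}$. Suppose that on edges of type $[n,1]$, the value of $h$ depends only on the class. We claim the same holds for all types $[n,d]$.

Let $\chi,\chi'$ be links of the same class and of degree $d\ge2$, centred at $x,x'$. Identify their bases. Lemma 3 gives a map $g$ with $g(x)=x'$, which is a product of $B$-isomorphisms and links over points $P_1,\dots,P_r$ of degree less than $d$. Links over distinct points commute. So $\chi'g\chi^{-1}$ is also a product of $B$-isomorphisms and links over $P_1,\dots,P_r$. By induction, $h(\chi'g\chi^{-1})=h(g)$. Hence $h(\chi)=h(\chi')$, proving the claim.

By Step 1, the claim applies to $n=8$ and $n=6$.

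*Step 3: the remaining edges of small degree.*

- In $\mathbb F_0(2)$, the three sides $[8,2]$ have the same class, since a quadratic point of $\mathbb P^1$ is determined up to projectivity by its residue field. Every quadratic field occurs: take a 2-point on the diagonal. So $h=0$ on type $[8,2]$.
- In $\mathbb P^2(1,3)$, the two sides $[8,3]$ have the same class. Every $\mathbb P^2(3)$ occurs in such a polygon, since its lines have no rational points. So $h(\mathbb P^2(3))=0$. By (F2), $h$ now vanishes on every del Pezzo edge of degree at least 5.
- The polygon $\mathbb P^2(1,4)$ shows that $h$ takes the same value on an edge $e$ of type $[5,1]$ as on the class $s(e)$ of type $[8,4]$. So Step 2 also applies to $n=5$.
- The polygon $Q(2,2)$ and Proposition 6 show that $h$ is constant on each triad.

*Step 4: quartic surfaces.* For a quartic del Pezzo edge $S$, put $\delta(S)=h(S)+h(c(S))$. By the description of cubic polygons in Proposition 7, every cubic surface $Z$ of rank 3 gives
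$$\sum_{\ell}\delta(Z_\ell)=0,$$
where $\ell$ runs over its $k$-lines and $Z_\ell$ is the contraction of $\ell$.

If $S$ is not an $X_5(1)$, take $Z=S_x$. Lemma 5 gives $\delta(S)=0$.

For distinct rational points $x,y$ of a surface $X_5$, take $Z=\operatorname{Bl}_{x,y}X_5$. Lemma 5 gives $\delta(\operatorname{Bl}_xX_5)=\delta(\operatorname{Bl}_yX_5)$. Compose $\theta_{X_5}$ with an element of $G$ representing this common value. This makes the value zero, and changes $h$ only on edges touching that vertex. Do this for every isomorphism class of $X_5$. Steps 1–3 are unaffected, and now $h(S)=h(c(S))$ for every quartic edge.

*Conclusion.* Define $\bar h$ on each element of $I$ as the value of $h$ on the corresponding surface, class or triad. Steps 1–4 show that this is well defined and that $h=\bar h\circ s$ on all edges. Hence the abelianization map of $G$ equals $\bar h\circ\operatorname{sgn}$, and $\ker(\operatorname{sgn})\subseteq[G,G]$. The reverse inclusion holds because $V$ is abelian. Surjectivity is Proposition 7. ∎

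## 6. Amalgams

Now let $k$ be any field. For imperfect $k$, we work with regular surfaces and use two results of [BFSZ]:

- Statement (F1) holds for regular surfaces over $k$ [BFSZ, §3].
- Links over $\mathbb P^1$ starting from a Hirzebruch surface are elementary transformations between Hirzebruch surfaces [BFSZ, Theorem C].

Fix a model $X_0$. For a set $\mathcal E$ of edges of $\Gamma$, let $G_{\mathcal E}\subseteq\operatorname{Bir}(X_0)$ be the group of self-maps that are products of isomorphisms and links in $\mathcal E$. The next lemma is a form of van Kampen's theorem.

**Lemma 9.** *Let $\mathcal B\subseteq\mathcal L$ be sets of edges, and let $\mathcal S$ be the complement of $\mathcal B$ in the set of all edges. Assume:*

*(i) every polygon with a side in $\mathcal B$ has all its sides in $\mathcal L$;*

*(ii) every endpoint of an edge of $\mathcal L$ is joined to $X_0$ by edges of $\mathcal L\cap\mathcal S$.*

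*Then $\operatorname{Bir}(X_0)=G_{\mathcal S}*_{G_{\mathcal L\cap\mathcal S}}G_{\mathcal L}$.*

*Proof.* Since $\Gamma$ is connected, (ii) implies that $\mathcal S$ connects all vertices. For each model $X$, choose $\theta_X\colon X\dashrightarrow X_0$ as a product of isomorphisms and links in $\mathcal S$. Use only links in $\mathcal L\cap\mathcal S$ when $X$ is an endpoint of an edge of $\mathcal L$, and take $\theta_{X_0}=\mathrm{id}$.

Send a generator $g\colon X\dashrightarrow X'$ to $\theta_{X'}g\theta_X^{-1}$. Regard this element as lying

- in $G_{\mathcal S}$, if $g$ is an isomorphism or a link in $\mathcal S$;
- in $G_{\mathcal L}$, if $g$ is a link in $\mathcal L$ or an isomorphism between endpoints of edges of $\mathcal L$.

When both rules apply, the element lies in $G_{\mathcal L\cap\mathcal S}$, so they agree in the amalgam. By (i), each defining relation in (F1) can be evaluated within one factor, where it holds. We obtain a homomorphism from the groupoid to the amalgam. Its restriction to $\operatorname{Bir}(X_0)$ is inverse to the natural map. ∎

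**Proof of Theorem A.** By [C], it suffices to treat fields that are not algebraically closed.

*Case 1: $k$ is not real closed.* Then $k[t]$ has irreducible polynomials of unbounded degree. For perfect $k$ this follows from the Artin–Schreier theorem. For imperfect $k$ of characteristic $p$, use $t^{p^r}-a$ with $a\notin k^p$.

Take $X_0=\mathbb F_1$. Let $\mathcal L$ consist of all edges of type $[8,d]$, and $\mathcal B$ of those with $d\ge8$. A rank 3 fibration dominating an edge of $\mathcal B$ has $K^2\le0$. So it is fibred over a curve, and (i) holds. Links of degree 1 give (ii).

Here $G_{\mathcal L}$ is the Jonquières group. Elements of $G_{\mathcal L\cap\mathcal S}$ preserve the ruling and are isomorphisms over every closed point of degree at least 8. One elementary transformation over such a point, followed by links of degree 1 back to $\mathbb F_1$, lies in $G_{\mathcal L}$ but not in $G_{\mathcal L\cap\mathcal S}$. The group $G_{\mathcal S}$ contains $\operatorname{PGL}_3(k)$, which does not preserve the ruling. So the amalgam is nontrivial.

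*Case 2: $k$ is real closed.* For $k=\mathbb R$ the result is due to Zimmermann [Z2]. Take $X_0=\mathbb P^2$. Let $\mathcal B$ consist of the edges of type $[6,2]$. Let $\mathcal L$ consist of these and the edges $\mathbb P^2(2)$, $Q(2)$ and $[6,1]$.

All closed points have degree at most 2. A polygon with a side in $\mathcal B$ is a square over a curve or a $Q(2,2)$, so (i) holds. Condition (ii) follows from (F2).

Put $G_0=G_{\mathcal L\cap\mathcal S}$. Links of type $[6,2]$ exist, because smooth fibres over quadratic points are split. So the signature is nonzero on $G_{\mathcal L}$. It vanishes on $G_0$, hence $G_0\ne G_{\mathcal L}$.

The standard quadratic involution $\sigma$ lies in $G_{\mathcal S}$. We show that $\sigma\notin G_0$. The polygon $\mathbb P^2(2,2)$ lets us eliminate links of type $[6,1]$ from any word representing an element of $G_0$. The links $Q(2)$ then cancel in pairs. So $G_0$ is generated by linear maps and maps $\mathbb P^2\dashrightarrow Q\dashrightarrow\mathbb P^2$. Each of the latter is linear, or quadratic with a rational base point $p$ and a base point $r$ of degree 2.

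For $f\in G$, let $\nu(f)$ be the number of odd integers among the degree $d$ of its linear system and its multiplicities at rational points, including infinitely near ones. Transforming the system by a quadratic map as above replaces $d$ and $m_p$ by
$$2d-m_p-2m_r\equiv m_p,\qquad d-2m_r\equiv d\pmod 2,$$
and permutes the other multiplicities at rational points. Hence $\nu=\nu(\mathrm{id})=1$ on $G_0$. But $\nu(\sigma)=3$. So $G_0\ne G_{\mathcal S}$, and the amalgam is nontrivial. ∎
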